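\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,enumitem,amssymb,amsmath,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{teoalpha}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}

\title{A supersingular approach to Abel--Jacobi maps in positive characteristic}
\author{Claude}
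\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over a finitely generated field of characteristic $p$, a homologically trivial cycle has one Abel--Jacobi invariant for each prime $\ell\ne p$, and in general nothing is known to relate the vanishing of these invariants. We show that on a generic abelian variety of dimension at least two, and on all of its powers, they are induced in every codimension by a single algebraic Abel--Jacobi map with values in a Mordell--Weil lattice. More generally, this holds for principally polarized abelian varieties whose moduli have small codimension in their Ekedahl--Oort stratum. It follows that Abel--Jacobi equivalence is independent of $\ell$ and that the Abel--Jacobi image is finitely generated. Beilinson's non-degeneracy and Hodge index conjectures also follow, modulo Abel--Jacobi equivalence, for the height pairing attached to the Hodge bundle. The proofs rest on a Lefschetz theorem for the supersingular locus.
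\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A family of homologically trivial cycles on complex varieties has a normal function, and the class of that normal function lies in a finitely generated group. All of the $\ell$-adic classes of the family are obtained from this one class by extending scalars, and its self-intersection is governed by the Hodge--Riemann relations. In positive characteristic one has only the $\ell$-adic classes. Achter, Casalaina-Martin and Vial \cite{ACMV} develop regular homomorphisms in families as an algebraic substitute for Abel--Jacobi maps over any field. Their theory treats algebraically trivial cycles, and even for these, in codimension two, the comparison with cohomology is open in characteristic $p$; see \cite[\S 8.3]{ACMV}. The purpose of this paper is to construct, for abelian varieties that vary sufficiently in moduli, an algebraic Abel--Jacobi map on \emph{all} homologically trivial cycles, and to prove that it computes every $\ell$-adic one.

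Let $X$ be a smooth projective variety over a field $K$ that is finitely generated over $\F_p$. For each prime $\ell\neq p$ there is an Abel--Jacobi map \cite[\S 9]{Jannsen}
\[
\AJ_\ell:\CH^i(X)_{\hom}\longrightarrow H^1\big(K,H^{2i-1}(X_{\bar K},\Z_\ell(i))/\mathrm{tors}\big).
\]
For divisors and zero-cycles this is the Kummer map of the Picard or Albanese variety, so the Lang--N\'eron theorem shows that its image is finitely generated and that its kernel is independent of $\ell$ up to torsion. In the remaining codimensions both statements are open in general. They are instances of the corresponding problems for homological equivalence on a model of $X$; for the latter see \cite{vDdB}.

Let $A$ be a principally polarized abelian variety of dimension $g$ over $K$. Denote by $d(A)$ the transcendence degree of its field of moduli, and by $e(A)$ the dimension of its Ekedahl--Oort stratum, that is, of the locus in moduli where the $p$-torsion group scheme is geometrically isomorphic to $A[p]$. We say that $A$ has \emph{large variation} if
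\[
d(A)\ge 1\quad\text{and}\quad e(A)-d(A)<\lfloor g/2\rfloor .
\]
For $g\geq 2$ this holds for the generic abelian variety, and for the generic points of every Ekedahl--Oort stratum of positive dimension. For ordinary $A$ it says that $d(A)>\lceil g^2/2\rceil$. We say that $X$ is \emph{generated by $A$} if the rational Chow motive of $X_{\bar K}$ is a direct summand of a sum of Tate twists of motives of powers of $A_{\bar K}$. Examples are abelian varieties isogenous to a power of $A$, and powers of a curve with Jacobian $A$. Fix a supersingular elliptic curve $E$ over $\F=\bar\F_p$.

\begin{teoalpha}\label{T:A}
Let $K$ be a finitely generated field of characteristic $p$, and let $X/K$ be a smooth projective variety generated by an abelian variety of large variation. For every $i$ there are an abelian variety $J$ over $\F$ and a homomorphism
\[
\nu:\CH^i(X)_{\hom}\longrightarrow \Hom(J,E)
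\]
such that, for every $\ell\ne p$, the $\Q_\ell$-linear maps induced by $\nu$ and by $\AJ_\ell$ on $\CH^i(X)_{\hom}\otimes\Q_\ell$ have the same kernel. Moreover:
\begin{enumerate}[label=(\roman*)]
\item \emph{(Independence of $\ell$)} Whether $\AJ_\ell(z)$ is torsion does not depend on $\ell$. The $\Q_\ell$-linear relations among classes $\AJ_\ell(z_1),\dots,\AJ_\ell(z_r)$ are generated by relations with integer coefficients, which are the same for all $\ell$.
\item \emph{(Lang--N\'eron theorem)} The image of $\CH^i(X)_{\hom}$ under $\prod_{\ell\ne p}\AJ_\ell$ is finitely generated.
\end{enumerate}
\end{teoalpha}

The field $K$ may be any finitely generated extension of a field of definition of $A$, with arbitrary ramification and inseparability. The theorem therefore covers every cycle on $X$ over every extension field. The map $\nu$ is obtained by specializing a cycle to finitely many curves over which $A$ becomes supersingular. There the odd cohomology is accounted for by copies of $E$, and the normal function is a morphism to a power of $E$. This also gives a description of Abel--Jacobi equivalence in terms of correspondences alone (Corollary~\ref{C:criterion}). Theorem~\ref{T:A} is proved in \S\ref{S:AJ}.

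Our second result concerns heights. Write $M^i(X)$ for the quotient of $\CH^i(X)_{\hom}\otimes\Q$ by Abel--Jacobi equivalence. By Theorem~\ref{T:A} it is finite-dimensional and independent of $\ell$. Beilinson \cite{Beilinson} defined an $\ell$-adic height pairing over function fields of curves, and conjectured that height pairings are non-degenerate and satisfy a Hodge index theorem. When $K$ has higher transcendence degree one has to choose a movable curve on a model of $K$. We use the generic curve cut out by the Hodge bundle and, along the fibers of the moduli map, by any very ample line bundle; see \S\ref{SS:curve} and \S\ref{SS:pairing}.

\begin{teoalpha}\label{T:B}
Let $K$ be as above, let $X$ be a power of an abelian variety of large variation over $K$, let $n=\dim X$, and let $L$ be an ample class on $X$. The height pairing
\[
\langle\ ,\ \rangle:M^i(X)\times M^{n+1-i}(X)\longrightarrow\Q_\ell
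\]
takes values in $\Q$, is independent of $\ell$, and is perfect. If $2i-1\le n$ and $z\in M^i(X)$ is non-zero with $L^{n-2i+2}z=0$, then
\[
(-1)^i\langle z,L^{n-2i+1}z\rangle>0 .
\]
\end{teoalpha}

In particular, a primitive cycle has height zero exactly when its Abel--Jacobi invariants are torsion. Theorem~\ref{T:B} is proved in \S\ref{S:heights}.

The supersingular locus has codimension about $g^2/4$ in the moduli space, so it is not obvious that specializing to it should lose no information. The reason is the following theorem, which is contained in Proposition~\ref{P:curve}. Here $\cA_{g,N}$ is the moduli scheme over $\F$ of principally polarized abelian varieties with a level structure of level $N\ge3$ prime to $p$.

\begin{teoalpha}\label{T:C}
Let $S$ be a smooth connected quasi-projective variety over $\F$, with a proper morphism to $\cA_{g,N}$ whose generic abelian variety has large variation. Then $S$ contains a connected projective curve $C_0$, over which the family is supersingular, such that $\pi_1(C_0)\to\pi_1(S)$ is surjective.
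\end{teoalpha}

The idea of using the ampleness of the Hodge bundle to move into the small supersingular strata comes from Oort's proof of the irreducibility of the moduli space in characteristic $p$ \cite{OortEO}. We carry it out with the Hasse invariants of Boxer \cite{Boxer} and Goldring--Koskivirta \cite{GK}. That supersingular points can control a fundamental group goes back to Ihara \cite{Ihara}, and the use of elliptic curves to describe cycles on supersingular abelian varieties appears in Fakhruddin \cite{Fakhruddin}.

The closest earlier results on independence of $\ell$ and positivity concern cycle classes on a single abelian variety. These include the theorems of Clozel \cite{Clozel} and Ancona \cite{Ancona}, and the Tate conjecture over finite fields and Hodge standard conjecture for abelian varieties announced in \cite{OpenAI}. Such results bear on Abel--Jacobi invariants in constant families. The invariants studied here are classes on the total space of a non-constant family, whose base is in general not known to have a motive of abelian type, and we use none of these results. For height pairings on abelian varieties see \cite{Kunnemann}, and for pairings over higher-dimensional function fields see \cite{RS,Kahn}.

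We do not settle these questions for arbitrary varieties, or for abelian varieties of small variation. We do not treat $\ell=p$, and we do not prove that Abel--Jacobi equivalence agrees with any finer equivalence relation.

\subsection*{Notation and Conventions}
Throughout, $\ell$ is a prime different from $p$, and Galois cohomology is continuous. For a variety $Y$ we write $H^j(Y)$ for its geometric \'etale cohomology with coefficients in $\Q_\ell$. The group $\CH^i(X)_{\hom}$ consists of the cycle classes that vanish in $H^{2i}(X_{\bar K},\Z_\ell(i))$ for all $\ell\neq p$. Such a class is \emph{Abel--Jacobi equivalent to zero} if its image under $\AJ_\ell$ is torsion. The Jacobian of a smooth projective connected curve $C$ is denoted $J_C$, and $V_\ell$ denotes the rational Tate module.

\section{Abel--Jacobi invariants in families}\label{S:families}

\subsection{The class of a family of cycles}
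Let $S$ be a smooth connected variety over $\F$, let $f:\cX\to S$ be smooth and projective, and set $\cH^j=R^jf_*\Q_\ell$. Denote by $\CH^i(\cX/S)_{\hom}$ the group of cycle classes on $\cX$ whose generic fiber is homologically trivial. Since $\cH^{2i}$ is lisse, such a class $Z$ vanishes in $H^0(S,\cH^{2i}(i))$, and the Leray spectral sequence assigns to it an element
\[
\alpha_\ell(Z)\in H^1(S,\cH^{2i-1}(i)).
\]
This construction commutes with pull-back along morphisms of smooth bases and with relative correspondences. Its restriction to the generic point is the Abel--Jacobi invariant of the generic fiber of $Z$, up to a sign convention \cite[\S 9]{Jannsen}. For a constant family $S\times Y$, it is the K\"unneth component of the class of $Z$ in $H^1(S)\otimes H^{2i-1}(Y)(i)$.

\subsection{Base change}
The first cohomology group of a lisse sheaf on a connected scheme is that of the fundamental group. We will use repeatedly that inflation along a surjection of profinite groups is injective on $H^1$. For instance, since $S$ is normal, restriction from $S$ to its generic point is injective on $H^1(S,\cH^j)$.

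\begin{lem}\label{L:basechange}
Let $K$ be finitely generated over $\F_p$, let $X/K$ be smooth and projective, and put $H=H^{2i-1}(X)(i)$. For any finite extension $K'$ of the compositum $K\F$, the map $H^1(K,H)\to H^1(K',H)$ is injective.
\end{lem}

\begin{proof}
Restriction to an open subgroup is injective with $\Q_\ell$-coefficients, and a purely inseparable extension does not change the Galois group. So we may take $K'=K\F$. The kernel is then $H^1(\Gal(K\F/K),H')$, where $H'$ is the subspace of $H$ fixed by the absolute Galois group of $K\F$. The group $\Gal(K\F/K)$ is topologically generated by Frobenius, which acts on $H'$ with weight $-1$ by the Weil conjectures. Hence $1$ is not an eigenvalue, and the kernel vanishes.
\end{proof}

\section{Normal functions for supersingular abelian varieties}\label{S:ss}

In this section $C$ is a smooth projective connected curve over $\F$, and $1\le i\le n$. Since $\operatorname{End}(E)$ has rank four, divisor classes span $H^1(E)\otimes H^1(E)(1)$, and therefore span $H^2(E^n)(1)$.

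\subsection{Algebraic normal functions}

\begin{pro}\label{P:normal}
There are an integer $b$, a homomorphism
\[
\nu_C:\CH^i(C\times E^n/C)_{\hom}\longrightarrow\Hom(J_C,E)^b,
\]
and, for every $\ell\neq p$, an injective linear map
\[
\iota_\ell:H^1(C)\otimes H^{2i-1}(E^n)(i)\longrightarrow\Hom(V_\ell J_C,V_\ell E)^b
\]
such that $\iota_\ell(\alpha_\ell(Z))=V_\ell(\nu_C(Z))$ for all $Z$.
\end{pro}

\begin{proof}
Choose divisors generating the N\'eron--Severi group of $E^n$. For each monomial $D$ of degree $n-i$ in these divisors and each projection $q:E^n\to E$, consider the correspondence $x\mapsto q_*(x\cdot D)$. List these correspondences as $\Gamma_1,\dots,\Gamma_b$. The map
\begin{equation}\label{E:gamma}
(\Gamma_{1*},\dots,\Gamma_{b*}):H^{2i-1}(E^n)(i)\longrightarrow H^1(E)(1)^b
\end{equation}
is injective. Indeed, an element of its kernel is orthogonal to every class $D\cdot q^*y$ with $y\in H^1(E)$. These classes span $H^{2n-2i+1}(E^n)$, because $H^*(E^n)$ is the exterior algebra on $H^1(E^n)$ and divisors span its degree two part.

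For $Z\in\CH^i(C\times E^n/C)_{\hom}$, the divisor class $\Gamma_{a*}Z$ on $C\times E$ has degree zero on the fibers over $C$. It thus defines a morphism $C\to\Pic^0_E=E$, and so a homomorphism $J_C\to E$. Take this to be the $a$-th coordinate of $\nu_C(Z)$. Under the usual identification $H^1(C)\otimes H^1(E)(1)=\Hom(V_\ell J_C,V_\ell E)$, this homomorphism is the K\"unneth component of the class of $\Gamma_{a*}Z$. We may therefore take $\iota_\ell$ to be the tensor product of \eqref{E:gamma} with $H^1(C)$.
\end{proof}

\begin{rem}
The assignment $Z\mapsto(C\to E^b)$ makes sense over any smooth base and commutes with pull-back. On algebraically trivial cycles it is a regular homomorphism in the sense of \cite{ACMV}. What is special to the supersingular case is the injectivity of \eqref{E:gamma}.
\end{rem}

\subsection{A Hodge index theorem}
Let $\epsilon_r$ be the pull-back of the class of a point under the $r$-th projection $E^n\to E$. A cohomology class is called \emph{algebraic} if it is a $\Q$-linear combination of cycle classes.

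\begin{pro}\label{P:index}
Let $L=\sum_r c_r\epsilon_r$ with $c_r\in\Q_{>0}$, and assume $2i-1\le n$. If $\alpha\in H^1(C)\otimes H^{2i-1}(E^n)(i)$ is a non-zero algebraic class with $\alpha L^{n-2i+2}=0$, then
\[
(-1)^i\int_{C\times E^n}\alpha^2L^{n-2i+1}>0 .
\]
\end{pro}

\begin{proof}
We omit Tate twists. For $I\subseteq\{1,\dots,n\}$ put $V_I=\bigotimes_{r\in I}H^1(E)$ and $R_I=\Q[\epsilon_r:r\notin I]/(\epsilon_r^2)$. The K\"unneth formula gives
\[
H^*(E^n)=\bigoplus_I V_I\otimes_\Q R_I .
\]
This decomposition is orthogonal for the Poincar\'e pairing and is given by algebraic projectors. On the summand indexed by $I$, the class $L$ acts as $L_I=\sum_{r\notin I}c_r\epsilon_r$. We may therefore assume that $\alpha$ lies in $H^1(C)\otimes V_I\otimes R_I^t$, where $R^t_I$ is the part of degree $t$ in the $\epsilon_r$, and $|I|=2s-1$ with $s+t=i$.

Put $n'=n-|I|$, so that $n-2i+1=n'-2t$. The hypothesis says that $\alpha\in H^1(C)\otimes V_I\otimes P$, where $P\subseteq R_I^t$ is the kernel of $L_I^{n'-2t+1}$. Now $R_I$ is the rational cohomology ring of $(\mathbb P^1_{\mathbb C})^{n'}$, and $L_I$ is an ample class. By the Hodge--Riemann relations, the form $\int xyL_I^{n'-2t}$ on $P$ is definite of sign $(-1)^t$.

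Let $Q$ be the $\Q$-space of algebraic classes in $H^1(E)\otimes H^1(E)$. It is a $\Q$-structure, and it is negative definite by the Hodge index theorem for surfaces. Grouping $2s-2$ of the factors of $V_I$ in pairs, we obtain
\[
V_I\otimes P=H^1(E)\otimes_\Q W,\qquad W=Q^{\otimes(s-1)}\otimes P,
\]
and the product form $(\ ,\ )$ on $W$ is definite of sign $(-1)^{i-1}$. Choose an orthogonal basis $(w_a)$ of $W$ and write $\alpha=\sum_a \delta_a\times w_a$ with $\delta_a\in H^1(C)\otimes H^1(E)$. Multiplying $\alpha$ by $w_aL_I^{n'-2t}$ and pushing forward to $C\times E$ gives $(w_a,w_a)\delta_a$. Hence $\delta_a$ is a rational divisor class. It is orthogonal to the fibers of both projections, so $\int\delta_a^2<0$ unless $\delta_a=0$. The assertion now follows from
\[
\int\alpha^2L^{n-2i+1}=\sum_a (w_a,w_a)\int_{C\times E}\delta_a^2 .\qedhere
\]
\end{proof}

\section{A Lefschetz theorem for the supersingular locus}\label{S:Lefschetz}

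\subsection{Ekedahl--Oort strata and Hasse invariants}
Write $\cA=\cA_{g,N}$, let $\cA^*$ be its minimal compactification, and let $\omega$ be the Hodge line bundle, which is ample on $\cA^*$. The Ekedahl--Oort strata $S_\varphi\subseteq\cA$ are indexed by the sequences $\varphi:\{0,\dots,g\}\to\Z$ with $\varphi(0)=0$ and $\varphi(j)\le\varphi(j+1)\le\varphi(j)+1$. Put $|\varphi|=\sum_j\varphi(j)$, and let $Y_\varphi$ be the closure of $S_\varphi$ in $\cA^*$, with its reduced structure. We need the following known facts.

\begin{teo}\label{T:EO}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item \cite{OortEO} The stratum $S_\varphi$ is locally closed of pure dimension $|\varphi|$.
\item \cite{ChaiOort,Harashita} If $\varphi(\lceil g/2\rceil)=0$, then $S_\varphi$ is contained in the supersingular locus.
\item \cite{OortSub} The supersingular locus of $\cA$ is proper. A supersingular abelian variety over an algebraically closed field is isogenous to a power of $E$.
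\item \cite{Boxer,GK} There is a section $h_\varphi$ of a positive power of $\omega$ on $Y_\varphi$ whose zero set is the union of the $Y_\psi$ strictly contained in $Y_\varphi$. The non-vanishing loci of the $h_\varphi$ form a partition of $\cA^*$ extending the Ekedahl--Oort stratification.
\end{enumerate}
\end{teo}

Let $Y_j$ be the reduced union of the $Y_\varphi$ with $|\varphi|\le j$, and set $m=\lfloor g/2\rfloor$.

\begin{lem}\label{L:Hasse}
The subscheme $Y_m$ is contained in the supersingular locus of $\cA$. There are an integer $a$, with $\omega^a$ very ample, and sections $h_j\in H^0(\cA^*,\omega^a)$ for $1\leq j\leq\dim\cA$, such that $Y_j\cap\{h_j=0\}=Y_{j-1}$ as sets.
\end{lem}

\begin{proof}
If $\varphi(\lceil g/2\rceil)\ge1$, then $|\varphi|\ge g-\lceil g/2\rceil+1=m+1$. So the strata of dimension at most $m$ are supersingular by Theorem~\ref{T:EO}(ii). By (iii) their closures in $\cA^*$ remain in the supersingular locus of $\cA$.

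Fix $\varphi$ with $|\varphi|=j$, and let $Y'$ be the reduced union of the $Y_\psi$ with $|\psi|\le j$ and $\psi\ne\varphi$. By (i) and (iv), the zero set of $h_\varphi$ is $Y_\varphi\cap Y_{j-1}$, and this set is also $Y_\varphi\cap Y'$. A power of $h_\varphi$ therefore vanishes on the scheme-theoretic intersection $Y_\varphi\cap Y'$, and glues with the zero section on $Y'$ to a section on $Y_j$. Raise these sections to a common weight and add them. We obtain a section on $Y_j$ with zero set $Y_{j-1}$. By Serre vanishing, all sufficiently high powers of it extend to $\cA^*$, and we may choose the powers so that the weight is the same for all $j$.
\end{proof}

\subsection{A movable supersingular curve}\label{SS:curve}

\begin{dfn}\label{D:model}
A \emph{model of large variation} is a smooth connected quasi-projective variety $S$ over $\F$, together with a proper morphism $S\to\cA$, such that the abelian variety over the generic point of $S$ has large variation.
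\end{dfn}

Fix such a model, and write $d$ and $e$ for the two invariants of its generic abelian variety. Choose a normal projective compactification $\bar S$ on which the map to $\cA$ extends to a morphism $\mu:\bar S\to\cA^*$. By properness, $S=\mu^{-1}(\cA)$. The image of $\mu$ has dimension $d$ and lies in $Y_e$. Choose a very ample line bundle $\mathcal O(1)$ on $\bar S$, put $r=\dim S-d$, and consider the affine space
\[
\mathbb V=H^0(\cA^*,\omega^a)^{d-1}\times H^0(\bar S,\mathcal O(1))^{r}.
\]
A point of $\mathbb V$ gives $\dim S-1$ sections of line bundles on $\bar S$. We denote by $C_\eta$ their common zero scheme over the generic point of $\mathbb V$, and call it the \emph{generic curve}.

\begin{pro}\label{P:curve}
There is a closed subscheme $\cC\subset S\times\Spec\F[[t]]$, projective and flat of relative dimension one over $\F[[t]]$, whose generic fiber is a base change of $C_\eta$, and whose special fiber $C_0$ has the following properties.
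\begin{enumerate}[label=(\roman*)]
\item The morphism $\mu$ maps $C_0$ into the supersingular locus.
\item The curve $C_0$ is connected, and $\pi_1(C_0)\to\pi_1(S)$ is surjective.
\end{enumerate}
\end{pro}

\begin{proof}
Recall Bertini's theorem \cite[Thm.~6.10]{Jouanolou}, valid in every characteristic: if a morphism from a geometrically irreducible variety to projective space has image of dimension at least two, then the preimage of the generic hyperplane is geometrically irreducible. Let $\bar S'\to\bar S$ be finite and surjective, with $\bar S'$ irreducible. Cut $\bar S'$ successively by the $d-1$ generic sections of $\omega^a$. Before each cut, the image in $\cA^*$ has dimension at least two. We arrive at a geometrically irreducible scheme of dimension $r+1$, and the same theorem applies to the $r$ generic sections of $\mathcal O(1)$. Thus
\begin{equation}\label{E:Bertini}
C_\eta\times_{\bar S}\bar S'\ \text{ is a geometrically irreducible curve.}
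\end{equation}

The hypothesis of large variation says that $e-m\le d-1$. We can therefore choose $v_0\in\mathbb V(\F)$ so that its first $d-1$ components include $h_{m+1},\dots,h_e$. (This is no condition if $e\le m$.) Since $\F[[t]]$ has infinite transcendence degree over $\F$, there is a point $v\in\mathbb V(\F[[t]])$ that reduces to $v_0$ and has algebraically independent coordinates. Let $\cC$ be the schematic closure in $\bar S\times\Spec\F[[t]]$ of the zero scheme of $v$ over $\F((t))$. It is projective and flat, and its generic fiber is a base change of $C_\eta$.

The special fiber $C_0$ is contained in the zero scheme of $v_0$. Hence $\mu(C_0)$ is contained in $Y_e\cap\{h_{m+1}=\dots=h_e=0\}\subseteq Y_m$, which proves (i) by Lemma~\ref{L:Hasse}. In particular $C_0\subset S$. The intersection of $\cC$ with $(\bar S\smallsetminus S)\times\Spec\F[[t]]$ is proper and has empty special fiber, so it is empty. Thus $\cC$ is contained in $S\times\Spec\F[[t]]$.

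Now let $S'\to S$ be a connected finite \'etale cover, and put $\cC'=\cC\times_SS'$. Applying \eqref{E:Bertini} to the normalization of $\bar S$ in $S'$ shows that the generic fiber of $\cC'$ is connected. By flatness it is dense, so $\cC'$ is connected. A connected proper scheme over a complete local ring has connected special fiber. Hence $C_0\times_SS'$ is connected for every such $S'$, which is (ii).
\end{proof}

\begin{rem}
The zero scheme of $v_0$ may have excess dimension, and the flat limit $C_0$ is in general reducible and non-reduced. On each of its normalized components, the $\ell$-adic monodromy of the abelian scheme is finite.
\end{rem}

\subsection{Restriction of cohomology}
Let $D_1,\dots,D_s$ be the irreducible components of $C_0$, with their reduced structures. For each $k$ choose a smooth projective connected curve $C_k$ with a finite surjective morphism $C_k\to D_k$. Passing from $C_0$ to the $C_k$ discards the loops of its dual graph. A weight argument shows that nothing is lost on $H^1$.

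\begin{teo}\label{T:restrict}
For every smooth projective morphism $\cX\to S$, every $j$ and every $\ell\ne p$, the pull-back
\[
H^1(S,\cH^j)\longrightarrow\bigoplus_{k=1}^s H^1(C_k,\cH^j)
\]
is injective.
\end{teo}

\begin{proof}
The schemes and morphisms in the statement, together with $C_0$, descend to a finite field. There $\cH^j$ is lisse and pointwise pure of weight $j$. Since $S$ is smooth, $H^1(S,\cH^j)$ has weights at least $j+1$ \cite[3.3.5]{Deligne}. By Proposition~\ref{P:curve}(ii), it injects into $H^1(C_0,\cH^j)$.

Let $\pi:\coprod_k C_k\to C_0$ be the natural finite surjective morphism, and consider the exact sequence
\[
0\longrightarrow\cH^j\longrightarrow\pi_*\pi^*\cH^j\longrightarrow\mathcal G\longrightarrow0
\]
on $C_0$. The sheaf $\mathcal G$ is pointwise pure of weight $j$. Its space of global sections embeds in a finite sum of stalks at closed points, and so is pure of weight $j$. The kernel of $H^1(C_0,\cH^j)\to\bigoplus_kH^1(C_k,\cH^j)$ is a quotient of that space. It therefore meets $H^1(S,\cH^j)$ in zero.
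\end{proof}

From now on, $\cX\to S$ is a fiber power of the abelian scheme pulled back from $\cA$, and $n$ is its relative dimension. By Proposition~\ref{P:curve}(i) and Theorem~\ref{T:EO}(iii), we may choose the covers $C_k\to D_k$ so that the generic fiber of $\cX_{C_k}$ is isogenous to $E^n$. Since an abelian scheme over a smooth curve is the N\'eron model of its generic fiber, we obtain isogenies of abelian schemes
\begin{equation}\label{E:u}
u_k:C_k\times E^n\longrightarrow\cX_{C_k}.
\end{equation}
They induce isomorphisms on the sheaves $\cH^j$, so Theorem~\ref{T:restrict} gives an injection
\begin{equation}\label{E:inj}
H^1(S,\cH^j)\hookrightarrow\bigoplus_{k=1}^sH^1(C_k)\otimes H^j(E^n).
\end{equation}

\begin{cor}\label{C:semisimple}
The space $H^1(S,\cH^j)$ is pure of weight $j+1$, and Frobenius acts on it semisimply.
\end{cor}

\begin{proof}
The map \eqref{E:inj} commutes with a power of Frobenius, and Frobenius acts semisimply on the cohomology of curves and of abelian varieties.
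\end{proof}

\section{The algebraic Abel--Jacobi map}\label{S:AJ}

\subsection{Construction over a model}
We keep the notation of \S\ref{S:Lefschetz}, and let $1\le i\le n$. For $Z\in\CH^i(\cX/S)_{\hom}$, let $Z_k\in\CH^i(C_k\times E^n/C_k)_{\hom}$ be its pull-back along $C_k\times E^n\to\cX_{C_k}\to\cX$. Put $J=\prod_kJ_{C_k}^b$ and define
\[
\nu(Z)=\big(\nu_{C_k}(Z_k)\big)_k\in\Hom(J,E).
\]

\begin{teo}\label{T:model}
Let $K'=\F(S)$. The homomorphism $\nu$ factors through $\CH^i(\cX_{K'})_{\hom}$. For every $\ell\ne p$, the kernel of the Abel--Jacobi map
\[
\CH^i(\cX_{K'})_{\hom}\otimes\Q_\ell\longrightarrow H^1\big(K',H^{2i-1}(\cX_{K'})(i)\big)
\]
is $(\ker\nu)\otimes\Q_\ell$.
\end{teo}

\begin{proof}
Composing \eqref{E:inj} with the maps of Proposition~\ref{P:normal} gives an injection
\[
\iota_\ell:H^1(S,\cH^{2i-1}(i))\hookrightarrow\Hom(V_\ell J,V_\ell E)\quad\text{with}\quad\iota_\ell\circ\alpha_\ell=V_\ell\circ\nu .
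\]
The natural map $\Hom(J,E)\otimes\Q_\ell\to\Hom(V_\ell J,V_\ell E)$ is injective as well. Hence the $\Q_\ell$-linear extensions of $\alpha_\ell$ and of $\nu$ have the same kernel. By \S\ref{S:families}, this is also the kernel of the Abel--Jacobi map of the generic fiber, viewed on $\CH^i(\cX/S)_{\hom}\otimes\Q_\ell$. In particular, since $\Hom(J,E)$ is torsion-free, $\nu$ kills every class with trivial generic fiber. Both assertions follow, because every cycle on $\cX_{K'}$ extends to $\cX$.
\end{proof}

\subsection{Independence of $\ell$ and finite generation}

\begin{proof}[Proof of Theorem~\ref{T:A}]
Let $X$ be generated by $A$. There are then finitely many correspondences $\Theta_\tau$ from $X_{\bar K}$ to powers $A_{\bar K}^{c_\tau}$ such that, for every $\ell$, the map
\begin{equation}\label{E:theta}
(\Theta_{\tau*})_\tau:H^{2i-1}(X)(i)\longrightarrow\bigoplus_\tau H^{2i_\tau-1}(A^{c_\tau})(i_\tau)
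\end{equation}
has a left inverse induced by correspondences. We may assume that the $\Theta_\tau$ have integer coefficients and that the summands are non-zero. Choose a finite extension of $K\F$ over which all these correspondences, and a level-$N$ structure on $A$, are defined. Choose a projective variety with this function field on which the moduli map extends to a morphism to $\cA^*$, and take a smooth projective alteration $\bar S$ of it \cite{deJong}. The preimage $S\subseteq\bar S$ of $\cA$ is a model of large variation, and $K'=\F(S)$ is finite over $K\F$.

Define $\nu(z)$ by applying the maps of Theorem~\ref{T:model} to the cycles $\Theta_{\tau*}z_{K'}$, and let $J$ be the product of the corresponding abelian varieties. The restriction from $K$ to $K'$ is injective on $H^1$ by Lemma~\ref{L:basechange}, and so is the map induced by \eqref{E:theta}. Since Abel--Jacobi maps commute with correspondences, the assertion about kernels follows from Theorem~\ref{T:model}. Part (i) is an immediate consequence.

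For (ii), let $G$ be the image of $\prod_\ell\AJ_\ell$, and put $T_\ell=H^{2i-1}(X_{\bar K},\Z_\ell(i))/\mathrm{tors}$. By what we have shown, $\nu$ induces a homomorphism from $G$ to the finitely generated group $\Hom(J,E)$, with kernel contained in $\prod_\ell H^1(K,T_\ell)_{\mathrm{tors}}$. It remains to see that this product is finite. The group $H^1(K,T_\ell)_{\mathrm{tors}}$ is a quotient of $H^0(K,T_\ell\otimes\Q_\ell/\Z_\ell)$. Spread $X$ out to a smooth projective family over a smooth $\F_p$-scheme with function field $K$, and let $F_x$ be a Frobenius element at a closed point. By the Weil conjectures, $\det(1-F_x\mid T_\ell)$ is a non-zero element of $\Z[1/p]$ that does not depend on $\ell$. The order of $H^0(K,T_\ell\otimes\Q_\ell/\Z_\ell)$ divides its $\ell$-part, so the product is finite.
\end{proof}

\subsection{Supersingular specialization}
The map $\nu$ depends on choices, but its kernel can be described without the curve $C_0$.

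\begin{cor}\label{C:criterion}
Let $S$ be a model of large variation and let $Z\in\CH^i(\cX/S)_{\hom}$. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $\alpha_\ell(Z)=0$ for some $\ell\ne p$.
\item $\alpha_\ell(Z)=0$ for all $\ell\ne p$.
\item For every point $x\in S$ whose geometric fiber $\cX_{\bar x}$ is supersingular, and every $\Gamma\in\CH^{n-i+1}(\cX_{\bar x}\times E)$, the divisor class $\Gamma_*Z_{\bar x}$ on $E_{\bar x}$ is torsion.
\end{enumerate}
\end{cor}

\begin{proof}
By the proof of Theorem~\ref{T:model}, both (i) and (ii) are equivalent to $\nu(Z)=0$. Assume (i), and let $\kappa$ be a finite extension of the residue field of $x$ over which $\Gamma$ is defined. By functoriality, the point $\Gamma_*Z_x\in E(\kappa)$ has trivial Kummer class in $H^1(\kappa,V_\ell E)$. Since $E(\kappa)/E(\F)$ is finitely generated and $E(\F)$ is torsion, this point is torsion.

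Assume (iii), and apply it to the generic points of the $D_k$ and the correspondences $\Gamma_a\circ u_k^*$. The morphisms $C_k\to E$ constructed in Proposition~\ref{P:normal} are then torsion, hence constant. So $\nu(Z)=0$.
\end{proof}

\begin{rem}
The groups in question contain classes of infinite order in intermediate codimension. The triple product of the generic curve of genus three is generated by its Jacobian, which has large variation. The moduli space of smooth curves of genus three contains complete curves \cite{OortSub}. On these the Gross--Schoen cycle has non-zero height, by Zhang's formula \cite{Zhang} and the positivity of the relative dualizing sheaf \cite{Szpiro}. Its Abel--Jacobi invariant on the generic fiber therefore has infinite order.
\end{rem}

\begin{rem}
Theorem~\ref{T:A} also holds for varieties generated by a product $A_1\times\dots\times A_c$ of abelian varieties of large variation whose fields of moduli are algebraically independent. In Proposition~\ref{P:curve} one then cuts by $d(A_j)-1$ sections of a power of the Hodge bundle of each factor, and afterwards by sections of $\mathcal O(1)$. Independence ensures that Bertini's theorem applies at each step, and the rest of the argument is unchanged.
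\end{rem}

\section{Height pairings}\label{S:heights}

\subsection{The pairing on the generic curve}\label{SS:pairing}
Let $X/K$ be a power of an abelian variety of large variation. Choose a model $S$ as in the proof of Theorem~\ref{T:A}, so that $X_{K'}$ is the generic fiber of $\cX\to S$, and choose a generic curve $C_\eta$ as in \S\ref{SS:curve}. By Proposition~\ref{P:curve}, it is a complete curve in $S$.

Let $z\in\CH^i(X)_{\hom}$ and $z'\in\CH^{n+1-i}(X)_{\hom}$, and extend their pull-backs to classes $Z$ and $Z'$ on $\cX$. Poincar\'e duality on the fibers gives a class $\alpha_\ell(Z)\cup\alpha_\ell(Z')\in H^2(S,\Q_\ell(1))$. We fix its sign so that, for a constant family, it is the push-forward of the product of the K\"unneth components. Define
\[
\langle z,z'\rangle=\int_{C_{\bar\eta}}\alpha_\ell(Z)\cup\alpha_\ell(Z')\in\Q_\ell ,
\]
where the integral is the trace map of the geometric generic curve. Up to the multiplicity of that curve, this is Beilinson's pairing \cite[\S 1]{Beilinson} for the abelian scheme over its normalization. It depends only on the classes of $z$ and $z'$ in $M^i(X)$ and $M^{n+1-i}(X)$. Theorem~\ref{T:B} holds for every choice of $S$ and $C_\eta$.

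\subsection{Positivity and non-degeneracy}

\begin{proof}[Proof of Theorem~\ref{T:B}]
Extend $L$ to a divisor class on $\cX$. A line bundle on an abelian scheme over a connected base that is ample on one fiber is ample on all of them. Hence $u_k^*L$ restricts to an ample class on the fibers of $C_k\times E^n\to C_k$, and this class is independent of the fiber. By Poincar\'e reducibility, $E^n$ is isogenous to a product of elliptic subvarieties that are pairwise orthogonal for this polarization, and each of them is isogenous to $E$. After composing $u_k$ with an isogeny of $E^n$, we may therefore assume that this class is $L_k=\sum_rc_{k,r}\epsilon_r$ with all $c_{k,r}>0$.

The trace map of a proper flat family of curves commutes with base change \cite[XVIII, 1.1]{SGA4}. Applying this to $\cC$, we may integrate over $C_0$ in place of $C_{\bar\eta}$. If $m_k$ is the multiplicity of $D_k$ in $C_0$, this gives
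\begin{equation}\label{E:height}
\langle z,z'\rangle=\sum_{k=1}^s\frac{m_k}{\deg(C_k/D_k)\,\deg u_k}\int_{C_k\times E^n}\alpha_\ell(Z_k)\cdot\alpha_\ell(Z'_k).
\end{equation}
The K\"unneth projectors of a product of curves are given by cycles that do not depend on $\ell$. So the classes in \eqref{E:height} are algebraic, and each integral is a rational number independent of $\ell$.

Now let $2i-1\le n$, and let $z\in M^i(X)$ be non-zero with $L^{n-2i+2}z=0$. Then $\alpha_\ell(Z)L^{n-2i+2}=0$, and so $\alpha_\ell(Z_k)L_k^{n-2i+2}=0$ for all $k$. By \eqref{E:inj}, at least one $\alpha_\ell(Z_k)$ is non-zero. The coefficients in \eqref{E:height} are positive, so Proposition~\ref{P:index} gives
\[
(-1)^i\langle z,L^{n-2i+1}z\rangle>0 .
\]

Finally, regard $M^i(X)$ as a $\Q$-subspace of $H^1(K,H^{2i-1}(X)(i))$. On an abelian variety, the inverses of the hard Lefschetz isomorphisms and the projectors of the Lefschetz decomposition are algebraic \cite[2A11 and 1.4.4]{Kleiman}. Being Galois-invariant, they are induced by correspondences with rational coefficients defined over $K$, so they preserve these subspaces. For $2i-1\le n$, it follows that $L^{n-2i+1}:M^i(X)\to M^{n+1-i}(X)$ is an isomorphism, and that
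\[
M^i(X)=\bigoplus_{j\ge0}L^jM^{i-j}(X)_{\mathrm{prim}} ,
\]
where $M^{i-j}(X)_{\mathrm{prim}}$ is the kernel of $L^{n-2(i-j)+2}$. This decomposition is orthogonal for the form $\langle z,L^{n-2i+1}z'\rangle$, because the Lefschetz decomposition of $\cH^{2i-1}$ is orthogonal. We have shown that the form is definite on each summand. Hence the pairing is perfect for $2i-1\le n$, and by symmetry for all $i$.
\end{proof}

\end{document}
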